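# A note on the values and zeros of *L*-series of half-integral weight

Claude

*Autonomous unpublished manuscript*

**Abstract:** We determine the local behaviour, just to the right of the critical line, of the $L$-series attached to any cusp form of half-integral weight $k\ge5/2$. Such a series has a functional equation but no Euler product, and Selberg's limit theorem is not available for it. It is proved that at height $T$, on every scale strictly between $1$ and $1/\log T$, the normalized series converges in law to a random multiple of the hyperbolic Gaussian analytic function. Its zeros therefore tend to the determinantal point process of the Bergman kernel, whatever the form may be. No unproved hypothesis is used. The main tool is a bound for bilinear forms in the Fourier coefficients which stays non-trivial until the two variables have nearly the same size.

*2020 Mathematics Subject Classification:* 11F37, 11M41, 60G55.

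**1. Preliminaries.** This section fixes notation and records what is needed about Fourier coefficients. The question and its answer are stated in the second section, and the remaining three contain the proof.

Let $k\ge5/2$ be half an odd integer, and let $\Gamma=\Gamma_1(Q)$. Since the level may always be raised, we assume that $Q$ is divisible by $8$ and by every prime below $256$. For $\gamma\in\Gamma$ with bottom row $(c,d)$ put
$$(f|\gamma)(z)=\Big(\frac cd\Big)(cz+d)^{-k}f(\gamma z),$$
with Shimura's symbol and the principal branch. This is a right action, because $(\frac cd)(cz+d)^{1/2}$ is the automorphy factor of the theta series. As $d\equiv1\pmod 8$, quadratic reciprocity gives
$$\Big(\frac cd\Big)=\Big(\frac d{|c|}\Big)\qquad(c\ne0),\tag{1}$$
with Kronecker's symbol on the right.

The space $S_k(Q)$ of cusp forms on $\Gamma$ is the direct sum of the spaces $S_k(Q,\psi)$ of forms with character $\psi$. With $e(z)=\exp(2\pi iz)$ we write
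$$f(z)=\sum_{m\ge1}a(m)m^{(k-1)/2}e(mz),\qquad f_h(z)=\sum_{m\ge1}a(hm)m^{(k-1)/2}e(mz).$$
The coefficients of a second form $f'$ are $a'(m)$. Implied constants may depend on the forms and on the level. Three known facts will be used.

First, let $f\in S_k(Q,\psi)$. Then $f_h$ is a cusp form of level $Qh$ and character $\psi\cdot(\frac{4h}{\cdot})$, and it has level $Q$ if all prime factors of $h$ divide $Q$. Retaining in $f$ only the terms with $l\mid m$ gives a cusp form of level $Ql^2$ and character $\psi$. See [16, Propositions 1.3 and 1.5].

Second, the Rankin–Selberg method (see [14]) gives
$$\lim_{X\to\infty}\frac1X\sum_{n\le X}a(n)\overline{a'(n)}=c_{k,Q}\langle f,f'\rangle,\qquad a(n)\ll n^{3/10},\tag{2}$$
where $c_{k,Q}>0$ and the bracket is the Petersson product.

Third, $S_k(Q)$ has a basis of forms with character which are eigenfunctions of all $T(p^2)$, $p\nmid Q$. By Shimura's correspondence [16] and Deligne's theorem [3], the normalized eigenvalues have modulus at most $2$. A member of this basis thus satisfies
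$$|a(p^2m)|\le3|a(m)|+|a(m/p^2)|\qquad(p\nmid Q).\tag{3}$$

Let $\mathcal S$ be the set of squarefree integers prime to $Q$, and put $a^\flat=a\cdot1_{\mathcal S}$. Let $\mathcal B$ be the set of integers $qs^2$ with $q\mid Q^\infty$ and $(s,Q)=1$. Every $n$ is uniquely the product of an element $b(n)$ of $\mathcal B$ and an element of $\mathcal S$.

**Lemma 1.** *Let $f,f'\in S_k(Q)$. Uniformly for $qs^2\in\mathcal B$ and $X>0$,*
$$\sum_{m\le X}|a(qs^2m)|^2\ll Xq^{2/3}s^{1/2},\tag{4}$$
$$\sum_{n\le X,\ b(n)>P}|a(n)|^2\le\varepsilon_PX,\qquad\text{where }\varepsilon_P\to0\text{ as }P\to\infty.\tag{5}$$
*For any $h,h',l\ge1$, the sequence $a(hm)\overline{a'(h'm)}$ has a mean value, and so has its restriction to squarefree $m$ prime to $l$. Both vanish unless $hh'\in\mathcal B$.*

*Proof.* For $p\mid Q$ the map $f\mapsto f_p$ is an endomorphism of $S_k(Q)$. By (2) its eigenvalues have modulus at most $p^{3/10}$. Hence the coordinates of $f_q$ in the above basis are $O(q^{1/3})$. For a member of the basis, (3) and induction on the number $\Omega(s)$ of prime factors give
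$$\sum_{m\le X}|a(s^2m)|^2\ll16^{\Omega(s)}X\le s^{1/2}X.$$
This proves (4). Then (5) follows, since $\sum q^{-1/3}s^{-3/2}$ converges.

For the last assertion we may suppose that $f,f'$ have characters. If $hh'\notin\mathcal B$, the characters of $f_h$ and $f'_{h'}$ differ, and forms of different characters are orthogonal. So (2) settles the unrestricted case. Finitely many conditions $p\nmid m$ or $p^2\nmid m$ can be imposed by inclusion and exclusion, without changing the characters. The $m$ divisible by the square of a large prime are negligible by (5), applied to $f_h$ and $f'_{h'}$. $\square$

**2. The question.** The series
$$L_f(s)=\sum_{n\ge1}a(n)n^{-s}$$
continues to an entire function of polynomial growth in vertical strips. It has a functional equation of Hecke's type, with critical line $\operatorname{Re}s=\frac12$. Let $N_f(\sigma,T)$ count its zeros $\rho$ with $\operatorname{Re}\rho>\sigma$ and $0<\operatorname{Im}\rho\le T$.

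For an Euler product it is the logarithm that is Gaussian on and near the critical line, as A. Selberg showed (see [15]). This also governs finite linear combinations of Euler products. E. Bombieri and D.A. Hejhal [1] proved, under the Riemann hypothesis and a spacing hypothesis, that suitable combinations have almost all their zeros on the line. Hejhal conjectured that the number of their zeros to the right of $\frac12+1/\Lambda$ is asymptotic to a multiple of $T\Lambda/\sqrt{\log\Lambda}$. Y. Lamzouri and Y. Lee [8] confirmed this for $\Lambda$ from $\log\log T$ up to a small power of $\log T$.

None of these arguments applies to $L_f$. H. Yoshida [18] found numerically that the Riemann hypothesis fails in examples of half-integral weight. J. Meher, S. Pujahari and K. Srinivas [9] obtained an analogue of Hardy's theorem. P. Ribeiro proved an estimate of Hardy–Littlewood type for the zeros on the line [12], and mean value and zero density bounds for Yoshida's example [13]. We know of no published limit law for the values or the zeros of $L_f$ as the critical line is approached. To find one is our problem.

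Let $g_0,g_1,\dots$ be independent standard complex Gaussian variables, and put
$$\mathcal G(w)=\frac{\sqrt2}{w+1}\sum_{j\ge0}g_j\Big(\frac{w-1}{w+1}\Big)^j\qquad(\operatorname{Re}w>0).$$
Its covariance is $\mathbb E\,\mathcal G(w)\overline{\mathcal G(w')}=1/(w+\overline{w'})$. Y. Peres and B. Virág [11, Theorem 1] proved that the zeros of $\sum g_j\zeta^j$ in the unit disc form the determinantal process with kernel $\pi^{-1}(1-\zeta\overline{\zeta'})^{-2}$. Accordingly the zeros of $\mathcal G$ have the $n$-point intensities
$$\det\Big(\frac1{\pi(w_i+\overline{w_j})^2}\Big)_{i,j\le n}.\tag{6}$$
This process is known to arise from Dirichlet series with independent random coefficients [2].

Further, let $\xi$ be completely multiplicative, with the $\xi(p)$ independent, uniform on the unit circle, and independent of $\mathcal G$. Let $\mathcal C(h,h')$ be the mean value of $a(hm)\overline{a(h'm)}$, and put
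$$V=\sum_{\substack{h,h'\in\mathcal B\\(h,h')=1}}\frac{\mathcal C(h,h')}{\sqrt{hh'}}\,\xi(h)\overline{\xi(h')}.\tag{7}$$

**Theorem.** *Let $f\in S_k(Q)$ be non-zero. The series (7) converges in mean square, and $V>0$ almost surely. Let $T,\Lambda\to\infty$ with $\Lambda=o(\log T)$, and let $t$ be uniformly distributed in $[0,T]$. Then*
$$F_T(w)=\Lambda^{-1/2}L_f\Big(\frac12+it+\frac w\Lambda\Big)$$
*converges in law to $\sqrt V\,\mathcal G(w)$, in the topology of locally uniform convergence on $\operatorname{Re}w>0$. The zeros of $F_T$ in this half-plane converge in law to the determinantal process (6).*

**Corollary.** (i) *For the same $T$ and $\Lambda$,*
$$N_f\Big(\frac12+\frac1\Lambda,T\Big)\ge(1+o(1))\frac{T\Lambda}{4\pi}.$$

(ii) *We have*
$$\sum_{\substack{\operatorname{Re}\rho>1/2\\0<\operatorname{Im}\rho\le T}}\Big(\operatorname{Re}\rho-\frac12\Big)\sim\frac T{4\pi}\log\log T.$$

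(iii) *If $A(T)\to\infty$, however slowly, then outside a set of $t\in[0,T]$ of measure $o(T)$,*
$$A(T)^{-1}\sqrt{\log T}\le|L_f(\tfrac12+it)|\le A(T)\sqrt{\log T}.$$

**3. A bilinear form.** The reason for the theorem is that the matrix $(a(mn))$ has small operator norm. For a multiplicative function it would be close to rank one. We shall read this norm as an inner product of the forms $f_n$, which leads to a large sieve on the bottom rows of $\Gamma$.

Let $\mathcal R$ be the set of these rows, that is, of primitive vectors $v\equiv(0,1)\pmod Q$. For $v,v'\in\mathcal R$ put
$$K_n(v,v')=\Big(\frac\lambda n\Big)\quad\text{if }v'\equiv\lambda v\pmod{Qn},$$
and $K_n(v,v')=0$ if there is no such $\lambda$. Such a $\lambda$ exists exactly when $Qn\mid\det(v,v')$, and then $\lambda\equiv1\pmod Q$. The matrix $K_n$ is a direct sum of positive semi-definite blocks of rank one.

For finite $S\subset\mathcal R$ let $\Delta(S)$ be the norm of $\sum_{N<n\le2N}K_n$ restricted to $S$. By positivity, $\Delta$ is monotone and subadditive in $S$. A symmetric convex set of area $A$ contains $O(1+A/n)$ primitive vectors of $\mathbb Z^2$ from a given sublattice of index $Qn$. Hence, if $S$ lies in such a set,
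$$\|K_n|_S\|\ll1+A/n,\qquad\Delta(S)\ll N+A.\tag{8}$$

**Lemma 2.** *Let $M\ge N\ge1$ and $Z=\min(N,M/N)^{1/200}$. Then*
$$\Delta(\{v\in\mathcal R:|v|^2\le M\})\ll M/Z.$$

Remark. This is a variant of the estimates of J. Friedlander and H. Iwaniec [6] for Jacobi-twisted sums over arithmetic progressions, and the switch to the complementary modulus is theirs. We give a proof, as we cannot afford any loss of a power of $\log M$.

*Proof.* By (8) we may assume that $Z$ is large. Put $H=\sqrt M$ and $U=H/(Z^4\sqrt N)$. By Minkowski's theorem the disc $|v|\le H$ is covered by the sets
$$B_u=\{v:|v|\le H,\ |\det(u,v)|\le2H/U\},$$
where $u\in\mathbb Z^2$ is primitive and $|u|\le U$. The area of $B_u$ is $O(A_u)$, where $A_u=M/(U|u|)\ge NZ^8$. We have $\sum A_u\ll M$, and the part of this sum with $|u|\le U/Z$ is $O(M/Z)$. By (8) we may therefore ignore these $u$, and also the vectors with $|v|<H/Z$.

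Fix one of the remaining $u$, and write $A=A_u$ and $R=A/N$, so that $Z^8\le R\le Z^9$. Let $S$ consist of the $v=(c,d)\in\mathcal R\cap B_u$ with $|v|\ge H/Z$ and with $c$ of a fixed sign. It suffices to show that $\Delta(S)\ll A/Z$.

Let $v\ne v'$ in $S$ be the bottom rows of $\gamma,\gamma'$, and let $(C,D)$ be that of $\gamma'\gamma^{-1}$. Then $|C|=|\det(v,v')|$ lies in $(0,4A]$, and $v'\equiv Dv\pmod C$. Put $\kappa(v)=(\frac cd)$. Since $c,c'$ have the same sign, the arguments of $cz+d$ and $c'z+d'$ differ by less than $\pi$. The cocycle relation for the theta factor thus gives $(\frac CD)=\kappa(v)\kappa(v')$. If $|C|=Qnr$, it follows from (1) and $(\frac DQ)=1$ that
$$K_n(v,v')=\kappa(v)\kappa(v')K_r(v,v').$$
Let $J_r$ be the matrix $K_r$ on $S$, with only those entries retained for which $N<|\det(v,v')|/(Qr)\le2N$. Taking the diagonal separately, we obtain
$$\Delta(S)\ll N+\Big\|\sum_{r\le R}J_r\Big\|\le N+\Big(\sum_{r,r'\le R}\|J_rJ_{r'}\|\Big)^{1/2}.\tag{9}$$

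In a row of $J_r$ the determinant takes $O(N)$ values, each $O(H/|v|)$ times. So $\|J_r\|\ll ZN$. There are $O(R^{3/2})$ pairs with $rr'\in\mathcal B$, and they contribute $\ll R^{3/2}Z^2N^2\le A^2/Z^2$ to the last sum in (9).

Suppose that $rr'\notin\mathcal B$, and put $q=Qrr'$. The $(v,v'')$ entry of $J_rJ_{r'}$ is a signed combination of $O(1)$ sums of
$$K_r(v,v')K_{r'}(v',v'')$$
over the $v'\in\mathcal R$ in a convex subset $\mathcal O$ of $B_u$. The summand depends only on $v'$ modulo $q$. There is a unit $\lambda\equiv1\pmod Q$ with $(\frac\lambda{rr'})=-1$, and multiplying $v'$ by $\lambda$ changes the sign of the summand. Hence the sum over all admissible classes modulo $q$ vanishes.

Complete $u$ to a basis $u,u'$ of $\mathbb Z^2$ with $|u'|\ll|u|$. In this basis the two coordinates on $B_u$ are $O(H/|u|)$ and at most $2H/U$, respectively. By Möbius inversion, the number of primitive vectors of $\mathcal O$ in a given primitive class modulo $q$ is
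$$\frac{\operatorname{area}\mathcal O}{q^2}\sum_{\substack{l\le2H/U\\(l,q)=1}}\frac{\mu(l)}{l^2}+O\Big(\frac H{|u|}\log N\Big).$$
The main term is the same for all classes, and $H/|u|\le A/\sqrt N$. So the entry is $O(R^4AN^{-1/3})$. Since $|S|\ll A$, these pairs contribute
$$\ll R^6A^2N^{-1/3}\le A^2Z^{54-200/3}\le A^2/Z^2.$$
Now (9) gives $\Delta(S)\ll A/Z$. $\square$

Let $\tau$ be the divisor function, and let $\tau_y(n)$ count the divisors of $n$ that have no prime factor above $y$.

**Lemma 3.** *For $n\in\mathcal S$, $y\ge2$ and fixed $j\ge1$,*
$$\sum_{m\le M}|a(mn)|^2\ll(M+n)\frac n{\varphi(n)},\tag{10}$$
$$\sum_{m\le X}|a^\flat(m)|^2\tau_y(m)^j\ll X(\log y)^{4^j}.\tag{11}$$
*For $M\ge N\ge1$ we have, with $\delta=1/4000$,*
$$\big\|(a^\flat(mn))_{m\le M,\ N<n\le2N}\big\|\ll(MN\log\log16N)^{1/2}\min(N,M/N)^{-\delta}.\tag{12}$$

Remark. The first bound of this kind is due to W. Duke and H. Iwaniec [4]. It is non-trivial for $N<M^{1/2-\varepsilon}$. Our argument needs the whole range.

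*Proof.* Let $n\in\mathcal S$, $\chi=(\frac\cdot n)$ and $g(z)=n^{-k/2}f(z/n)$. Then
$$f_n(z)=n^{-1/2}\sum_{l\bmod n}g(z+l).$$
If the upper right entry of $\gamma\in\Gamma$ is divisible by $n$, then (1) shows that $g|\gamma=\chi(d)g$. Therefore, for fixed $z$, the number
$$G(u)=(\operatorname{Im}z)^{k/2}(g|\gamma)(z)$$
depends only on the top row $u$ of $\gamma$ modulo $n$, and $G(\lambda u)=\chi(\lambda)G(u)$ for units $\lambda$. It is bounded independently of $n$ and $z$, because $f$ is a cusp form. Every primitive $u$ modulo $n$ occurs, and we put $G(u)=0$ for the others.

If $v$ is the bottom row of $\gamma$, then
$$\Phi_n(v):=(\operatorname{Im}z)^{k/2}(f_n|\gamma)(z)=n^{-1/2}\sum_{\det(u,v)\equiv1\ (n)}G(u).$$
In particular $\Phi_n(\lambda v)=\chi(\lambda)\Phi_n(v)$. Since $\chi$ is primitive, the sum of $G(u)$ over $\det(u,v)\equiv l$ is $\chi(l)\sqrt n\,\Phi_n(v)$. The evaluation of the Gauss sum gives
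$$\Big|\sum_{u\bmod n}G(u)e(\det(u,v)/n)\Big|=n|\Phi_n(v)|.$$
By Parseval's identity, the sum of $|\Phi_n(v)|^2$ over the primitive $v$ modulo $n$, taken up to units, is $O(n^2/\varphi(n))$. These classes are the blocks of $K_n$. So for any numbers $x_n$ supported on $\mathcal S\cap(N,2N]$, duality yields
$$\sum_{v\in S}\Big|\sum_nx_n\Phi_n(v)\Big|^2\ll\Delta(S)\sum_n|x_n|^2\frac{n^2}{\varphi(n)}.\tag{13}$$
For a single $n$, the factor $\Delta(S)$ may be replaced by $\|K_n|_S\|$.

We integrate $(\operatorname{Im}z)^k|\sum x_nf_n(z)|^2$ over $0<\operatorname{Re}z<1$, $\operatorname{Im}z>1/M$ against the invariant measure $d\mu$, and fold the strip into a fundamental domain. This gives
$$\sum_{m\le M}\Big|\sum_nx_na(mn)\Big|^2\ll\int_{\Gamma\backslash\mathbb H}\sum_{v\in S_z}\Big|\sum_nx_n\Phi_n(v)\Big|^2d\mu(z),\tag{14}$$
where $S_z$ consists of the $v\in\mathcal R$ in the ellipse $|cz+d|^2<M\operatorname{Im}z$, of area $\pi M$. For a single $n$, (8) now proves (10).

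For squarefree $m$, let $s$ be the product of the smaller half, rounded down, of its prime factors up to $y$. Then $s\le\sqrt m$ and $\tau_y(m)\le2\tau(s)^2$, a familiar device of van der Corput. By (10), the sum in (11) is $\ll X\prod_{p\le y}(1+4^j/(p-1))$, as required.

We turn to (12). Write $z=\sigma z_1$, with $z_1$ in the standard modular domain and $\sigma$ in a finite subset of $\mathrm{SL}_2(\mathbb Z)$. Then $|v|^2\ll M\operatorname{Im}z_1$ on $S_z$. Where $\operatorname{Im}z_1\le\sqrt Z$, Lemma 2 gives $\Delta(S_z)\ll M/\sqrt Z$. The rest of the domain has measure $O(1/\sqrt Z)$, and there $\Delta(S_z)\ll M$ by (8). Put $\Xi=MN\log\log16N$. By (13) and (14), the matrix $(a(mn))$ with $m,n\in\mathcal S$ in the stated ranges has norm $O(\Xi^{1/2}Z^{-1/4})$.

It remains to insert the factor $\sum_{l\mid(m,n)}\mu(l)$. By linearity we may assume (3). The terms with $l\le Z^{1/5}$ give submatrices, of total norm $O(\Xi^{1/2}Z^{-1/20})$. By (3) and (10), the matrix formed by the other terms has squared Hilbert–Schmidt norm at most
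$$\sum_{r>Z^{1/5}}36^{\omega(r)}\sum_{\substack{n'\le2N/r\\n'\in\mathcal S}}\ \sum_{m'\le M/r}|a(m'n')|^2\ll\Xi Z^{-1/10}.$$
Here $r=(m,n)$, and $\omega$ counts prime factors. This proves (12). $\square$

**4. Moments.** For $f\in S_k(Q)$ and $\phi\in C_c^\infty(\mathbb R)$ put
$$\alpha(n)=\frac{a^\flat(n)}{\sqrt n}\phi\Big(\frac{\log n}\Lambda\Big),\qquad Y(f,\phi)=\Lambda^{-1/2}\sum_n\alpha(n)\xi(n).$$
Let $[f,f']$ be the mean value of $a^\flat(n)\overline{a'^\flat(n)}$.

**Lemma 4.** *As $\Lambda\to\infty$, all mixed moments of the $Y(f,\phi)$ and their conjugates tend to those of a circularly symmetric complex Gaussian family with covariance*
$$[f,f']\int_0^\infty\phi(x)\overline{\phi'(x)}\,dx.$$

Remark. That small contractions force a Gaussian limit is a known principle on Wiener chaos [10]. For other Gaussian sums of $\xi(n)$ see [17].

*Proof.* Consider a moment with $\nu\ge1$ factors. Index them by a set $I=I_+\sqcup I_-$ of *vertices*, those in $I_-$ being conjugated. Let $\alpha_i$ be the corresponding coefficients, conjugated for $i\in I_-$.

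An *edge* is a non-empty set $E\subset I$ with as many elements in $I_+$ as in $I_-$. It is *simple* if $|E|=2$. Let $c_E$ be the joint cumulant of the corresponding copies of $\xi(p)$ and $\overline{\xi(p)}$. It equals $1$ for a simple edge, and the cumulant of a set which is not an edge vanishes by rotation invariance. Expressing moments by cumulants, prime by prime, we find that our moment is $\Lambda^{-\nu/2}\mathcal M$, where
$$\mathcal M=\sum_{(d_E)}\prod_Ec_E^{\omega(d_E)}\prod_{i\in I}\alpha_i\Big(\prod_{E\ni i}d_E\Big).\tag{15}$$
No coprimality need be imposed. Indeed, the $\alpha_i$ are supported on squarefree numbers, so the edges with $p\mid d_E$ are automatically disjoint.

We divide (15) into $\Lambda^{O(1)}$ boxes $D_E/2<d_E\le D_E$, where each $D_E\ge1$ is a power of $2$. Attach each factor $c_E^{\omega(d_E)}$ to one vertex of $E$. In a box the summand is then a product of arrays $W_i$, where $W_i$ depends on the $d_E$ with $E\ni i$. We shall use repeatedly the following form of the generalized Hölder inequality (see [5]), obtained by applying Cauchy's inequality to one variable at a time.

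$(*)$ *If each variable occurs in at least two arrays, the sum of their product is at most the product of their $\ell^2$-norms.*

Below, $C$ denotes constants depending only on $\nu$. By (11) we always have $\|W_i\|_2\ll\Lambda^C$. Let $y\asymp\Lambda^B$ be a power of $2$, with $B$ to be chosen, and call $E$ *long* if $D_E>y$.

*First reduction.* Let $E$ be long, $i\in E$, and let $D'$ be the product of the sizes of the other edges at $i$. We claim that the box is negligible in either of two cases:

(a) $E$ is not simple;

(b) $E$ is simple, $D'>y$, and $\max(D_E/D',D'/D_E)>y$.

Regard $W_i$ as a matrix, with rows indexed by $d=d_E$ and columns by the other variables, whose product we call $m$. By (11), the entries with $\max(\tau(d),\tau(m))>\Lambda^{B_0}$ have $\ell^2$-norm $O(\Lambda^{C-B_0/2})$. We treat them by $(*)$. The remaining matrix $W_i'$ arises from $(\alpha_i(dm))$ by repeating columns and rescaling rows and columns, at the cost of a factor $\Lambda^{CB_0}$ in the norms.

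In case (a) we note that
$$\sum_{m\asymp D'}|\alpha_i(dm)|^2\ll d^{-1/5},$$
by (10) if $D'>d^{1/4}$ and by (2) otherwise. Apply $(*)$ with $d$ fixed, and then sum over $d$, which still occurs in at least three other arrays.

In case (b), Fourier inversion separates the variables in $\phi$. Then (12) shows that $W_i'$ has operator norm $O(\Lambda^{CB_0}y^{-\delta})$. If $E=\{i,j\}$, summation over $d$ merges $W_i'$ and $W_j$ into one array, of $\ell^2$-norm at most $\|W_i'\|\,\|W_j\|_2$. Identifying any further variables common to the two only lowers this norm. Every remaining variable still occurs in two arrays, so $(*)$ applies.

In both cases the box contributes $O(\Lambda^{C-B_0/2}+\Lambda^{CB_0}y^{-\delta})$. We choose $B_0$, and then $B$, so large that all such boxes together give $o(1)$.

In the other boxes every long edge is simple. If a vertex lies on two long edges, the failure of (b) shows that their sizes are within a factor $y$ of each other. No vertex lies on three, since the smallest of them would satisfy (b).

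*Second reduction.* Suppose that all long edges are simple and that at most two meet at any vertex. We show that $\|W_i\|_2\ll\Lambda^\varepsilon$. Let $X=\prod_{E\ni i}D_E$. Let $D$ be the smaller long size at $i$ if there are two, and $D=1$ otherwise. Then $D^2\le X$, and
$$\|W_i\|_2^2\ll\frac1X\sum_{D/2<d\le D}\ \sum_{n\le X,\ d\mid n}|a^\flat(n)|^2\tau_y(n)^C.$$
By (10), the terms with $\tau_y(n)^C\le\Lambda^\varepsilon$ give $O(\Lambda^\varepsilon)$. For any $j$, the other terms give at most
$$\Lambda^{-j\varepsilon}X^{-1}\sum_{n\le X}|a^\flat(n)|^2\tau(n)\tau_y(n)^{C(j+1)}\ll\Lambda^{8-j\varepsilon}(\log y)^{O_j(1)},$$
by Cauchy's inequality and (11). This is $O(1)$ if $j$ is large.

Now let the graph formed by the long edges have $r$ connected components. The number of boxes with this graph that are left by the first reduction is $\ll\Lambda^r(\log\Lambda)^C$, so by $(*)$ they contribute $O(\Lambda^{r+\varepsilon})$. Here $r\le(\nu-1)/2$, unless the long edges form a perfect matching $\pi$ of $I_+$ with $I_-$. In that case, the boxes in which some long edge has size at most $y_1=y^{2^{\nu+1}}$ contribute $O(\Lambda^{\nu/2-1+\varepsilon})$. Hence
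$$\mathcal M=\sum_\pi\mathcal M_\pi+o(\Lambda^{\nu/2}),$$
where $\mathcal M_\pi$ is the part of (15) with $d_E>y_1$ for $E\in\pi$ and $d_E\le y$ for $E\notin\pi$.

*The main term.* Fix $\pi$, and let $h_i$ be the product of the $d_E$ with $i\in E\notin\pi$. Consider a box in which the largest $D_E$ with $E\notin\pi$ equals $D$. Then $h_i\le D^{2^\nu}\le\sqrt{y_1}$, and all multiplicities and cumulant factors are $O(D^\varepsilon)$. By (10) we have $\|W_i\|_2\ll D^\varepsilon$ for all $i$.

At a vertex on the edge of size $D$, (12) gives the operator norm $O(D^{\varepsilon-\delta})$, the rows being indexed by the long variable. We merge the arrays in pairs along $\pi$. Every other edge meets at least two pairs, so $(*)$ bounds the box by $O(D^{-\delta/2})$. The boxes with $D>D_0$ therefore contribute $O(\Lambda^{\nu/2}D_0^{-\delta/3})$.

Now fix the $d_E$ with $E\notin\pi$. For $\{i,j\}\in\pi$, Lemma 1 and partial summation show that
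$$\Lambda^{-1}\sum_{m>y_1}\alpha_i(h_im)\alpha_j(h_jm)$$
tends to a limit $\lambda_{ij}(h_i,h_j)$. It vanishes unless $h_i=h_j\in\mathcal S$, and is then $O(1/\varphi(h_i))$ by (10). Also $\lambda_{ij}(1,1)$ is the covariance stated in the lemma. Letting $\Lambda$, and then $D_0$, tend to infinity, we get
$$\Lambda^{-\nu/2}\mathcal M_\pi\longrightarrow\sum_{(d_E),\,E\notin\pi}\ \prod_{E\notin\pi}c_E^{\omega(d_E)}\prod_{\{i,j\}\in\pi}\lambda_{ij}(h_i,h_j).$$
The series converges absolutely, because in any non-zero term the product of the $h_i$ over $i\in I_+$ is squarefull.

Collect the terms with given $(h_i)$. Their coefficient is a product over primes. Suppose that $p$ divides the $h_i$ of exactly $r\ge1$ pairs. Its factor is the sum of $\prod c_E$ over those partitions of the union of these pairs which have no block in $\pi$. By inclusion and exclusion this is $\mathbb E(|\xi(p)|^2-1)^r=0$.

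Only the term with all $h_i=1$ survives. Thus the moment tends to $\sum_\pi\prod\lambda_{ij}(1,1)$, which is Wick's formula. $\square$

**5. Passage to the limit.** We first replace $L_f$ by a Dirichlet polynomial. The argument is classical.

**Lemma 5.** *For fixed $K$ and $|\sigma-\frac12|\le K/\log T$,*
$$\int_{-T}^T|L_f(\sigma+it)|^2dt\ll T\log T.\tag{16}$$
*For $\frac12\le\sigma\le\frac32$,*
$$\int_{-2T}^{2T}\Big|L_f(\sigma+it)-\sum_{n\le T}a(n)n^{-\sigma-it}\Big|^2dt\ll T^{3/2-\sigma}\log T.\tag{17}$$

*Proof.* Put $s'=s+(k-1)/2$ and $\vartheta=\pm(\pi/2-1/T)$. Then
$$\int_0^\infty f(ixe^{i\vartheta})x^{s'-1}dx=(2\pi e^{i\vartheta})^{-s'}\Gamma(s')L_f(s).$$
Cuspidality at $0$ and $\infty$ gives $x^k|f(ixe^{i\vartheta})|^2\ll T^k\exp(-c(x+1/x)/T)$ for some $c>0$. Plancherel's theorem and Stirling's formula now bound the integral of $|L_f|^2$ over $T\le|t|\le2T$ by $O(T\log T)$. Dyadic summation yields (16).

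Multiply the difference in (17) by $\exp(s^2/T^2)$. The integral of its squared modulus over the line $\operatorname{Re}s=\sigma$ is logarithmically convex in $\sigma$. It is $O(T\log T)$ at $\sigma=\frac12$, by (16) and the mean value theorem for Dirichlet polynomials [7, Theorem 9.1]. It is $O(1)$ at $\sigma=\frac32$, by (2). This gives (17). $\square$

*Proof of the Theorem.* By (17), truncating the series in $F_T(w)$ at $n\le T$ causes a mean square error
$$\ll\frac{\log T}\Lambda\exp\Big(-\operatorname{Re}w\,\frac{\log T}\Lambda\Big)=o(1).$$
The mean value theorem and (2) then show that $\mathbb E|F_T(w)|^2\ll1$, locally uniformly in $\operatorname{Re}w>0$. By Montel's theorem the laws of the $F_T$ are tight. It remains to find the limits of the finite-dimensional distributions.

Fix $P\ge Q$. Let $\mathcal A_P$ be the finite set of integers $r$ with $b(r)\le P$ and with no prime factor above $P$. Put $Q_P=Q\prod_{r\in\mathcal A_P}r$. The $n$ with $b(n)\le P$ are exactly the products $rm$ with $r\in\mathcal A_P$ and $m$ squarefree and prime to $Q_P$.

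We use Section 4 at the level $Q_P$, to which all these $f_r$ belong. Let $Y_T$ denote $Y$ with $n^{-it}$ in place of $\xi(n)$. Take $\phi_0\in C_c^\infty(\mathbb R)$ with $1_{[-1,1]}\le\phi_0\le1$, and put
$$\phi_w(x)=e^{-wx}\phi_0(x/P),\qquad F_{T,P}(w)=\sum_{r\in\mathcal A_P}r^{-1/2-it}\,Y_T(f_r,\phi_w).$$
For fixed $r$ we have $r^{-w/\Lambda}\to1$. Hence the mean value theorem and (5) give
$$\limsup_{T\to\infty}\mathbb E|F_T(w)-F_{T,P}(w)|^2\ll_w\varepsilon_P+e^{-2P\operatorname{Re}w}.\tag{18}$$

The polynomials $Y_T$ have length $\exp(O(\Lambda))=T^{o(1)}$. So any fixed mixed moment of the $Y_T$ and the $p^{-it}$, $p\le P$, differs by $O(T^{-1+o(1)})$ from the same moment of the $Y$ and the $\xi(p)$. The $Y$ are independent of these $\xi(p)$, and Lemma 4 applies to them. By the method of moments, $F_{T,P}$ converges in finite-dimensional distributions to a process which, given $\xi$, is complex Gaussian with covariance
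$$V_P\int_0^\infty\phi_w(x)\overline{\phi_{w'}(x)}\,dx,\qquad V_P=\sum_{r,r'\in\mathcal A_P}\frac{\xi(r)\overline{\xi(r')}}{\sqrt{rr'}}[f_r,f_{r'}]\ge0.$$
As $P\to\infty$, the integral tends to $1/(w+\overline{w'})$.

Let $h,h'$ be coprime and free of primes above $P$. The coefficient of $\xi(h)\overline{\xi(h')}/\sqrt{hh'}$ in $V_P$ is $\sum l^{-1}[f_{lh},f_{lh'}]$, taken over the $l$ with $lh,lh'\in\mathcal A_P$. By Lemma 1, at the original level, it vanishes unless $h,h'\in\mathcal B$. It is also the mean value of $a(hm)\overline{a(h'm)}$ restricted to $b(hm),b(h'm)\le P$. So it tends to $\mathcal C(h,h')$, by (5).

By (4), the Fourier coefficients of $V_P$ are $O(\beta(h)\beta(h'))$ uniformly in $P$, where $\beta(qs^2)=q^{-1/6}s^{-3/4}$. We have
$$\sum_{h\in\mathcal B}\beta(h)^2h^{1/5}<\infty.\tag{19}$$
Hence (7) converges in mean square, and $V_P\to V$ in that sense. Together with (18), this proves that $F_T$ tends in law to $\sqrt V\,\mathcal G$.

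Next, $V\ge0$, and $\mathbb EV=\mathcal C(1,1)>0$ by (2). Take any finite set of the coordinates $\xi(p)$. By (19), for almost all values of the other coordinates, the Fourier coefficients of $V$ in the chosen ones decay exponentially. Thus $V$ is real-analytic in them, and vanishes either identically or on a null set. The event $V=0$ is therefore independent of every finite set of coordinates. By Kolmogorov's zero-one law it has probability $0$ or $1$, and $\mathbb EV>0$ excludes the latter.

So $\sqrt V\,\mathcal G$ almost surely has the same zeros as $\mathcal G$. By Hurwitz's theorem, the counting measure of the zeros depends continuously, in the vague topology, on a holomorphic function that is not identically zero. The last assertion follows. $\square$

*Proof of the Corollary.* The expected number of zeros of $F_T$ in the rectangle $1<\operatorname{Re}w<K$, $0<\operatorname{Im}w<1$ is at most $N_f(\frac12+\frac1\Lambda,T+1)/(T\Lambda)$. By the Theorem and Fatou's lemma, its lower limit is at least $\int_1^K(4\pi x^2)^{-1}dx$. Replacing $T$ by $T-1$ and letting $K\to\infty$, we get (i).

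The sum in (ii) equals $\int_{1/2}^\infty N_f(\sigma,T)\,d\sigma$. Since $\Lambda$ is arbitrary in (i), that bound is uniform for $\log\log T\le\Lambda\le\log T/\log\log T$. Integrating over this range gives the lower bound in (ii). On the other hand, Littlewood's lemma shows that the sum is
$$\frac1{2\pi}\int_0^T\log|L_f(\tfrac12+it)|\,dt+O(T).$$
By Jensen's inequality and (16), this is at most $\frac T{4\pi}\log\log T+O(T)$.

For (iii), consider the entire functions
$$(\log T)^{-1/2}L_f\big(\tfrac12+it+w/\log T\big).$$
Their laws are tight by (16). Let $\mathcal F$ be a limit along some sequence of $T$. For each integer $K$, take $T$ far enough along this sequence and put $\Lambda=(\log T)/K$. The Theorem at $w=1$ then shows that $\sqrt K\mathcal F(K)$ tends in law to $\sqrt V\,\mathcal G(1)$ as $K\to\infty$. This limit has no atom at $0$, so almost surely $\mathcal F$ is not identically zero.

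The law of $\mathcal F$ is invariant under vertical translations, and its zeros are isolated. Hence $\mathcal F(0)\ne0$ almost surely. As this holds for every such limit, (iii) follows. $\square$

**Concluding remark.** The weight enters decisively through the quadratic character in the proof of Lemma 3. In integral weight that character is trivial, and (12) is false for Hecke eigenforms.

Two matters are left open. Part (i) of the Corollary is only a lower bound for an individual $\Lambda$, although (ii) shows that it is sharp on logarithmic average. Also, the Theorem stops short of $\Lambda\asymp\log T$, where high moments are out of reach. If the Gaussian law persisted there, the Kac–Rice formula would suggest that a self-dual $L_f$ has the proportion $1/\sqrt3$ of its zeros on the critical line. We have no proof of this.
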